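\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\Des}{\operatorname{Des}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}

\begin{document}

\begin{center}
{\Large A quadratic isoperimetric function for a class of Artin groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}

\noindent{\it We prove a quadratic isoperimetric inequality for every Artin group whose defining graph has no triangle with labels $2,3,m$, $m\ge3$. This includes all Artin groups without the label $3$, and so all even Artin groups. For these it lowers Juh\'asz's bound $n^6$ to the optimal bound $n^2$, as he conjectured. The proof uses a building-like map to the Coxeter group and a potential function on words.}

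\section*{Introduction}

Let $\Gamma$ be a finite simple graph with vertex set $S$, each edge $\{s,t\}$ of which carries an integer label $m_{st}\ge2$. If distinct $s,t$ are not adjacent, put $m_{st}=\infty$. The \emph{Artin group} $A=A(\Gamma)$ has the presentation
\[\tag{I}
\mathcal P(\Gamma)=\langle\, S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\,\rangle .
\]
Adding the relations $s^2=1$ gives the Coxeter group $W$. For $T\subseteq S$ we write $A_T$ and $W_T$ for the groups defined by the subgraph spanned by $T$, and we call $T$ \emph{spherical} if $W_T$ is finite. We work under the hypothesis
\[\tag{II}
\Gamma\text{ contains no triangle with labels }2,\ 3,\ m,\text{ where }m\ge3 .
\]
Triangles with labels $2,2,3$ are allowed.

\medskip
\noindent{\bf Examples.} Condition (II) holds in each of the following cases.
\begin{enumerate}
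\item No label is $3$. This covers even and right-angled Artin groups.
\item No label is $2$, that is, $A$ is of large type.
\item $\Gamma$ has no triangles.
\end{enumerate}

A word in $S^{\pm1}$ is \emph{null} if it represents $1$ in $A$. The \emph{area} of a null word $z$ is the least $k$ such that $z$ is freely equal to a product of $k$ conjugates of relators of (I) and their inverses. A function $f$ is an \emph{isoperimetric function} if $\Area(z)\le f(n)$ for all null words of length $|z|\le n$.

Quadratic isoperimetric functions are known for Artin groups of spherical type \cite{Ch}, of sufficiently large type \cite{HR12,HR13}, of dimension two \cite{HO19} and of FC type \cite{HO21}. Juh\'asz \cite{J} obtained the bound $n^6$ when no label is $3$, and conjectured that the exponent can be lowered to $2$. For the same groups, Blasco-Garc\'ia, Cumplido and Morris-Wright \cite{BCM} solved the word problem in quadratic time, and with Holt and Rees they extended this to all diagrams without $A_3$ or $B_3$ \cite{BCHMR}. That running time is not a bound on area, since one of their rewriting steps can contain quadratically many commutations. The word problem has recently been shown to be decidable in all Artin groups, with no complexity bound \cite{O1}. Not all Artin groups are CAT(0) groups \cite{O2}.

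\subsection*{Main Theorem}

{\it If $\Gamma$ satisfies {\rm(II)}, then there is a constant $C$ such that $Cn^2$ is an isoperimetric function for $\mathcal P(\Gamma)$. If $\Gamma$ has at least one edge, then no isoperimetric function is $o(n^2)$.}

\medskip
\noindent{\bf Corollary.} {\it Every Artin group without the label $3$, and in particular every even Artin group, satisfies a quadratic isoperimetric inequality.}

\medskip
For example, take four generators with $m_{ab}=m_{bc}=m_{cd}=4$ and all other labels $2$. This group is in none of the four classes for which a quadratic bound was recalled above.

One would like a quadratic bound for every Artin group. That is not proved here: the argument does not treat the triangles excluded by (II).

\subsection*{Outline of the proof of the Main Theorem}

The difficulty is visible in rank three. Let $m_{rs}=2$ and $m_{rt}=m_{st}=4$. Then
\[
trt\,s^Nr^N\,t^{-1}s^{-1}t^{-1}\;=\;r^N\,t\,r\,s^{-1}t^{-1}s^N .
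\]
The right side is only two letters shorter, but the rewriting moves $r^N$ past $s^N$, which takes $N^2$ commutations. So we do not try to shorten a word at linear cost. We divide its letters into two kinds, \emph{loose} and \emph{anchored}, in such a way that every exchange of the above sort moves loose letters to the left and anchored letters to the right. The sum of the places of the loose letters then pays for all these exchanges together.

The two kinds are defined using a map to $W$ which behaves like the Weyl distance from a chamber of a building. In a graph with edges labelled by $S$, a \emph{$T$-component} is a component of the subgraph formed by all vertices and the edges with labels in $T$.

\medskip
\noindent{\bf Theorem A.} {\it There are a directed graph $\CC$ with edges labelled by $S$, a vertex $o$, and a map $\delta$ from the vertices of $\CC$ to $W$ with $\delta(o)=1$, such that the following holds. For spherical $T$, every $T$-component is a copy of the Cayley graph of $A_T$ on which $\delta=b\cdot d$, where $b$ is the shortest element of $bW_T$ and $d\colon A_T\to W_T$ is a profile (Definition \ref{profile}).}

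\medskip
In particular every null word labels a closed path at $o$. A \emph{marked word} is a null word in which one subword, possibly empty, is distinguished (Definition \ref{marked}).

\medskip
\noindent{\bf Theorem B.} {\it There is a constant $C_1$ with the following property. For every $n$ there is an integer-valued function $\Theta$ on the marked words of length at most $n$, with $|\Theta|\le C_1n^2$, such that for every non-empty marked word $z$ of length at most $n$ there is a marked word $z'$ with}
\[
|z'|\le|z|,\qquad \Theta(z')<\Theta(z),\qquad \Area(z\,z'^{-1})\le2\bigl(\Theta(z)-\Theta(z')\bigr).
\]

\subsection*{Proof of the Main Theorem}

Start with a null word $z$ of length at most $n$, with empty mark, and apply Theorem B repeatedly. As $\Theta$ is bounded and decreases, we reach the empty word. Adding the inequalities gives $\Area(z)\le4C_1n^2$.

If $\{s,t\}$ is an edge, then $A_{\{s,t\}}$ embeds in $A$ \cite{vdL} and contains $\mathbb Z^2$. Hence $A$ is not hyperbolic, and by Gromov's gap theorem \cite{Bo} it has no isoperimetric function which is $o(n^2)$. \hfill$\Box$

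\medskip
Several ideas below have earlier sources. Carrying a cancellation along a chain of two-generator subwords is the method of \cite{HR12} and \cite{BCM}. The construction of $\CC$ is modelled on the free constructions of buildings by Ronan and Tits \cite{R,RT}. The facts on syllables in Lemma \ref{syll} are known \cite{AS,Cr,MM}.

Section 1 contains the results we need on Coxeter groups and on two-generator Artin groups. Theorem A is proved in Section 2 and Theorem B in Section 3. We assume (II) throughout.

\section{Preliminary Results}

\subsection{Descents in the Coxeter group}

Distinct generators $s,t$ \emph{commute} if $m_{st}=2$, and are \emph{linked} otherwise. A \emph{pair} is a set $\{s,t\}$ with $3\le m_{st}<\infty$. Let $\lk(s)$ be the set of generators other than $s$ which commute with $s$.

An irreducible spherical set with at least three elements contains a triangle with labels $2,3,m$, where $3\le m\le5$. So by (II) every spherical set is a union of mutually commuting \emph{blocks}, each a single generator or a pair.

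Let $\ell$ be the length function of $W$, and let $\Des(w)=\{s:\ell(ws)<\ell(w)\}$ be the set of \emph{descents} of $w$. For a pair $\{s,t\}$ write $w=bx$, with $b$ shortest in $wW_{\{s,t\}}$, and define the \emph{position} $\pos_{st}(w)=\ell(x)$. We use the following standard facts \cite{BB}.
\begin{itemize}
\item $\Des(w)$ is spherical. Hence two linked descents of $w$ form a pair, and every other descent commutes with both of them.
\item Both $s$ and $t$ are descents of $w$ if and only if $\pos_{st}(w)=m_{st}$. If $s\in\Des(w)$, then $\pos_{st}(ws)=\pos_{st}(w)-1$, and $t\in\Des(ws)$ if and only if $\pos_{st}(w)\ge2$.
\item If $c\in\lk(s)$, then $s\in\Des(w)$ if and only if $s\in\Des(wc)$. If $c\in\lk(s)\cap\lk(t)$, then $\pos_{st}(wc)=\pos_{st}(w)$.
\end{itemize}

\begin{lemma}\label{lock}
Let $\{s,t\}$ be a pair, and suppose that $s\in\Des(w)$ and $\pos_{st}(w)\ge2$. Let $r\in\Des(w)\setminus\{s,t\}$ be linked to $s$ or to $t$. Then $\pos_{st}(w)=2$, the generator $r$ commutes with $s$, both $r$ and $t$ lie in $\Des(ws)$, and $m_{st},m_{rt}\ge4$.
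\end{lemma}

\begin{proof}
We use induction on $\ell(w)$. Note that $t\in\Des(ws)$.

Suppose $r$ is linked to $s$. Then $\{r,s\}$ is a pair and $\pos_{rs}(ws)=m_{rs}-1\ge2$. The induction hypothesis applies to $ws$, the pair $\{r,s\}$ and the descent $t$. It gives both $m_{rs}-1=2$ and $m_{rs}\ge4$, which is absurd.

So $r$ commutes with $s$ and is linked to $t$. Then $r,t\in\Des(ws)$, so $\{r,t\}$ is a pair, and (II) gives $m_{st},m_{rt}\ge4$. If $\pos_{st}(w)\ge3$, then $s\in\Des(wst)$, whereas $\pos_{rt}(wst)=m_{rt}-1\ge3$. This contradicts the induction hypothesis for $wst$, the pair $\{r,t\}$ and the descent $s$.
\end{proof}

\begin{lemma}\label{double}
Let $\{r,t\}$ and $\{s,t\}$ be pairs with $m_{rs}=2$. There is no $y\in W$ with $\{r,t\}\subseteq\Des(yr)$ and $\{s,t\}\subseteq\Des(ys)$.
\end{lemma}

\begin{proof}
Take a shortest such $y$. By (II), $m_{rt},m_{st}\ge4$. Hence $t\in\Des(y)$, and $yt$ has position at least $2$ for both pairs and has the descents $r$ and $s$. Lemma \ref{lock}, applied to each pair in turn, gives $\{s,t\}\subseteq\Des(ytr)$ and $\{r,t\}\subseteq\Des(yts)$. So $ytrs$ is a shorter example.
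\end{proof}

\begin{definition}
A descent $s$ of $w$ is \emph{inner (for $t$)} if $\{s,t\}$ is a pair and $2\le\pos_{st}(w)<m_{st}$. It is \emph{outer} if it is linked to another descent of $w$.
\end{definition}

\begin{lemma}\label{inner}
\begin{itemize}
\item[(a)] Let $s$ be a descent of $w$ which is inner for $t$, and let $c\ne s$ be a descent of $w$. Then $c$ commutes with $s$, and $s$ is a descent of $wc$ which is inner for $t$.
\item[(b)] If $s$ is an outer descent of some element of a coset $wW_{\lk(s)}$, then $s$ is an inner descent of no element of that coset.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $c\ne t$. The claim is clear if $c$ commutes with $s$ and $t$. Otherwise Lemma \ref{lock} shows that $c$ commutes with $s$ and that $\{c,t\}$ is a pair contained in $\Des(ws)$. Put $y=wsc$. Then $t\in\Des(y)$ and $s\in\Des(ys)$, so $\pos_{st}(ys)\ge2$. By Lemma \ref{double}, $\pos_{st}(ys)<m_{st}$. Since $ys=wc$, we are done.

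(b) Being inner is preserved when we multiply by a descent $c\in\lk(s)$, by (a). So is being outer, because $c$ then commutes with both members of the pair concerned. If both properties occurred in the coset, then both would hold at its shortest element. This contradicts the first assertion of (a).
\end{proof}

\subsection{Two-generator Artin groups}

In this subsection $\{s,t\}$ is a pair, $m=m_{st}$, $G=A_{\{s,t\}}$, and $\Delta=sts\cdots$ with $m$ letters. The \emph{name} of a letter $s^{\pm1}$ is $s$. We write $\|V\|$ for the number of syllables of a reduced word $V$, that is, of maximal subwords whose letters have the same name. A \emph{line} is a coset $g\langle s\rangle$ or $g\langle t\rangle$, viewed as a path in the Cayley graph.

Conjugation by $\Delta$ permutes $\{s,t\}$. So right multiplication by $\Delta$ is an automorphism of the directed Cayley graph which takes lines to lines. Let $\KK$ be the quotient graph by $\langle\Delta\rangle$. Every element of $G$ is uniquely $P\Delta^k$, where $P$ is a positive word with no alternating subword of length $m$ \cite{BS,MM}. Consequently $\KK$ is a tree of directed $m$-gons, and each vertex lies in exactly two of these \emph{polygons}. A reduced word projects to a path without backtracking. Two consecutive letters of it lie in the same polygon exactly when they have the same sign and different names. A word is determined by its initial vertex in $G$ and its projection.

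\begin{lemma}\label{syll}
\begin{itemize}
\item[(a)] A non-empty reduced word representing $1$ in $G$ has at least $2m$ syllables.
\item[(b)] Suppose that two different reduced words with at most $m$ syllables represent the same element. Then both have $m$ syllables, they begin with different names, and their exponents $k_1,\dots,k_m$ and $l_1,\dots,l_m$ satisfy $|k_i|=|l_{m+1-i}|$.
\item[(c)] Let $V$ be reduced with $\|V\|\le m$, and let $U\ne V$ be any word representing the same element. Then $|U|\ge|V|$, and $|U|>|V|$ if $\|V\|<m$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a non-empty cyclically reduced word representing $1$, read cyclically. Its name changes in two disjoint situations: where the sign changes, and where consecutive letters lie in one polygon. The exponent sum is zero, so there are at least two changes of sign and at least two polygons are used. The polygons used form a finite tree, which has at least two leaves. Each visit to a leaf goes all the way round it, and gives at least $m-1$ changes of name. So there are at least $2m$ syllables. This proves (a).

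Suppose there are exactly $2m$. Then the polygons used form a chain, each end polygon is traversed once, and each other polygon is crossed by a single edge, which is retraced on the way back. The two end polygons are traversed with opposite signs. The $k\ge0$ letters on the way from one to the other all have the same sign, as otherwise there would be more than two changes of sign. Hence two opposite syllables have length $k+1$ and all the others have length $1$. Applying this to the quotient of the two words in (b) proves (b).

By \cite[Proposition 4.3]{MM}, a reduced word is geodesic if the lengths of its longest positive and its longest negative alternating subwords add up to at most $m$, and it is the only geodesic for its element if they add up to less than $m$. For $V$ this sum is at most $\|V\|$, which gives (c).
\end{proof}

Call lines $Q$ and $Q'$ \emph{parallel} if $Q'=Q\Delta^k$ for some $k$. Letters with the same projection to $\KK$ lie on parallel lines.

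\begin{lemma}\label{par}
A reduced path joining two different parallel lines has at least $m-1$ syllables.
\end{lemma}

\begin{proof}
Let the lines have names $p$ and $p'$, and let $\omega$ label the path. We may assume that $\omega$ does not begin with $p^{\pm1}$ or end with $p'^{\pm1}$. In $G$ we have $\omega=p^a\Delta^k$ for some $a,k$, and so $p\,\omega=\omega\,p'$. If $\omega$ were empty the lines would coincide. So $p\,\omega\,p'^{-1}\omega^{-1}$ is reduced, and Lemma \ref{syll}(a) gives $2\|\omega\|+2\ge2m$.
\end{proof}

A \emph{shuffle} of two words is an interleaving of them which keeps the order within each. A letter of $S^{\pm1}$ is \emph{neutral} if its name lies in $\lk(s)\cap\lk(t)$.

\begin{lemma}\label{match}
There is a constant $C_0$, depending only on $m$, with the following property. Let $V$ be reduced with $\|V\|\le m$, let $U$ represent the same element of $G$, and put $D=1+|U|-|V|$. Read both words from the same vertex.
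\begin{itemize}
\item[(a)] There is an order-preserving matching between letters of $U$ and letters of $V$ such that matched letters have the same projection to $\KK$, and at most $C_0D$ letters in all are unmatched.
\item[(b)] Let $Z$ be a shuffle of $U$ with a neutral word $Y$. There is a shuffle $Z'$ of $V$ with $Y$, in which the matched letters and the letters of $Y$ come in the same order as in $Z$, such that $\Area(ZZ'^{-1})\le C_0D|Z|$.
\end{itemize}
\end{lemma}

\begin{proof}
Implied constants depend only on $m$.

(a) Call a polygon \emph{plain} if it contains exactly one letter of $V$. All but $O(1)$ letters of $V$ lie in plain polygons. Indeed, $V$ has at most $m-1$ changes of name, so this is clear if $V$ never returns to a polygon which it has left. If $V$ does return, then in between it runs round some polygon. These $m$ letters meet all the syllables of $V$, so all letters of $V$ have one sign. Deleting the $m$ letters leaves the projection of a reduced word with at most two syllables, and that word never returns, since $m\ge3$.

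The edges of a plain polygon separate the endpoints of the projection of $V$. So $U$ has at least one letter in each plain polygon. If it has exactly one, then this letter projects to the same edge as the letter of $V$, and we match the two. The number of plain polygons in which $U$ has two or more letters is at most $|U|-|V|+O(1)$. So $O(D)$ letters are unmatched. Both paths cross each polygon containing matched letters once, so they cross these polygons in the same order.

(b) The matched letters cut $U$ and $V$ into corresponding gaps $\alpha_i$ and $\beta_i$, of total length $O(D)$, and $\alpha_i$ and $\beta_i$ have the same endpoints in $\KK$. With $O(D|Y|)$ commutations we make each $\alpha_i$ a contiguous subword of $Z$. Let $\beta_i'$ be the word which, read from the initial vertex of $\alpha_i$, has the same projection as $\beta_i$. Then $\alpha_i=\beta_i'\Delta^{k_i}$ in $G$, with $m|k_i|\le|\alpha_i|+|\beta_i|$. Since $G$ has a quadratic isoperimetric function \cite{Ch}, making all these replacements costs $O(D^2)$.

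Now move the $O(D)$ factors $\Delta^{\pm1}$ to the right end. Moving one factor past one letter costs $O(1)$ and does not change the projections of the letters named $s$ or $t$. What remains is a shuffle of $Y$ with a word which has the same initial vertex and projection as $V$, and so is $V$. The factors $\Delta^{\pm1}$ cancel freely, by exponent sums. As $D\le|U|+1$, the total cost is $O(D|Z|)$.
\end{proof}

\section{The graph $\CC$}

\subsection{Profiles}

If $\omega$ is a reduced word in a pair, let $\overline\omega$ be the product in $W$ of the names of its syllables. Let $w_T$ denote the longest element of $W_T$.

\begin{definition}\label{profile}
A \emph{profile} of a block $T$ is a map $d\colon A_T\to W_T$ of one of the following forms.

If $T=\{s\}$, then either $d(1)=1$ and $d(s^k)=s$ for $k\ne0$, or $d$ is constantly $s$.

If $T=\{s,t\}$ is a pair with label $m$, then $d$ is given on certain \emph{low words} as follows, and $d=w_T$ on all other elements.
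\begin{itemize}
\item \emph{Vertex type.} The low words are the reduced words $\omega$ with $\|\omega\|<m$, and $d(\omega)=\overline\omega$.
\item \emph{Line type.} Fix $x\in W_T$ with $s\in\Des(x)$; the roles of $s$ and $t$ may be exchanged. The low words are the words $s^k\omega$, where $k\in\mathbb Z$, and $\omega$ is reduced, does not begin with $s^{\pm1}$ and has $\|\omega\|<m-\ell(x)$. We put $d(s^k\omega)=x\overline\omega$. For $x=w_T$ the profile is constant.
\end{itemize}
Different low words represent different elements, by Lemma \ref{syll}(a). We call these elements \emph{low}.

A \emph{profile} of a spherical set $T$ is a product of profiles of its blocks, composed with any left translation of $A_T$. Its \emph{root} is the set on which $\ell\circ d$ is least.
\end{definition}

The root is a coset of a subgroup $A_R$ with $R\subseteq T$.

\begin{lemma}\label{prof}
Let $d$ be a profile of a spherical set $T$.
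\begin{itemize}
\item[(a)] On each coset $hA_R$ with $R\subseteq T$ we have $d=b\cdot d'$, where $b$ is shortest in $bW_R$ and $d'$ is a profile of $R$.
\item[(b)] If $h$ is not in the root and $R=\Des(d(h))$, then $d$ takes a value shorter than $d(h)$ on $hA_R$.
\item[(c)] Each non-empty set $\{h:\ell(d(h))\le j\}$ spans a connected subgraph of the Cayley graph.
\end{itemize}
\end{lemma}

\begin{proof}
It is enough to check (a) and (b) for a block. In (a) only the case of a line $h\langle r\rangle$ in a pair needs an argument. On a line without low elements, $d$ is constantly $w_T$. So let $h$ be low.

Suppose that $r\notin\Des(d(h))$. We claim that $d(hr^k)=d(h)r$ for $k\ne0$. If $\ell(d(h))<m-1$, this holds by definition. If $\ell(d(h))=m-1$, then the word $hr^k$ is reduced and is not a low word. It cannot be equal in $G$ to a low word, since that would give a relation with fewer than $2m$ syllables. This proves the claim.

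Suppose that $r\in\Des(d(h))$. Either the line is the root of a profile of line type, and $d$ is constant on it, or deleting the last syllable of $h$ brings us to the previous case. This proves (a).

For (b), delete the last syllable of $h$ if $h$ is low. Otherwise $R$ is the whole block.

In (b), no value of $d$ on $hA_R$ is longer than $d(h)$. By induction, every element of the set in (c) is therefore joined within that set to the root, and the root is connected.
\end{proof}

\subsection{Proof of Theorem A}

We construct increasing labelled graphs $\CC_j$, with maps $\delta$ to the elements of $W$ of length at most $j$, such that the following holds.
\begin{itemize}
\item[$(*_j)$] For every spherical $R$ and every $R$-component $K$ of $\CC_j$ there are an element $b$, shortest in $bW_R$, and a profile $d$ of $R$, such that $K$ is isomorphic to the subgraph of the Cayley graph of $A_R$ spanned by $\{h:\ell(b\,d(h))\le j\}$, and $\delta$ corresponds to $b\,d$.
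\end{itemize}
Let $\CC_0$ be the single vertex $o$, with $\delta(o)=1$.

Assume $(*_j)$. Let $\ell(w)=j+1$ and $T=\Des(w)$. Each $T$-component of $\CC_j$ on which $\delta$ takes values in $wW_T$ is the part $\{d\ne w_T\}$ of a Cayley graph of $A_T$. Complete it to the whole Cayley graph, and put $\delta=w$ on the new vertices. Doing this for all $w$ and all such components gives $\CC_{j+1}$. An old vertex $\xi$ receives new $s$-edges only from the completion belonging to $w=\delta(\xi)s$. Hence each completed graph is a whole $T$-component of $\CC_{j+1}$.

We verify $(*_{j+1})$ for a spherical set $R$. For $w$ of length $j+1$ put $I_w=R\cap\Des(w)$. The edges with labels in $R$ at a new vertex over $w$ have their labels in $I_w$. The $I_w$-component of this vertex is a Cayley graph of $A_{I_w}$. By Lemma \ref{prof}(a),(c), its old part is either empty or an $I_w$-component of $\CC_j$.

If the old part is empty, then this $I_w$-component is a whole $R$-component of $\CC_{j+1}$. Write $w=bx$ with $b$ shortest in $wW_R$, so that $\Des(x)=I_w$. On a block of $R$ disjoint from $I_w$ take the profile with root $\{1\}$. On a block contained in $I_w$ take the constant profile. On a pair which meets $I_w$ in one generator take the profile of line type given by the corresponding factor of $x$. The product has root $A_{I_w}$ and value $x$ there, as required.

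Every other $R$-component of $\CC_{j+1}$ contains exactly one $R$-component $K$ of $\CC_j$. It is obtained from $K$ as follows: for each $w$ of length $j+1$ and each $I_w$-component $L\subseteq K$ lying over $wW_{I_w}$, complete $L$ to a Cayley graph of $A_{I_w}$, with $\delta=w$ on the new vertices. Let $b,d$ be given by $(*_j)$ for $K$. By Lemma \ref{prof}, the subgraph of the Cayley graph of $A_R$ spanned by $\{h:\ell(b\,d(h))\le j+1\}$ is obtained from $K$ in exactly the same way. Two label-preserving embeddings of the connected graph $L$ in the Cayley graph of $A_{I_w}$ differ by a translation. So the two completions agree, and $(*_{j+1})$ holds.

Let $\CC=\bigcup_j\CC_j$. Since $W_T$ is finite for spherical $T$, each $T$-component is complete after finitely many steps. \hfill$\Box$

\subsection{The types of letters}

A \emph{line} of $\CC$ is an $\{s\}$-component $Q$. By Theorem A there is an element $\delta(Q)\in W$, with descent $s$, such that one of the following holds.
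\begin{itemize}
\item $Q$ is \emph{gated}: $\delta=\delta(Q)s$ at one vertex, the \emph{gate}, and $\delta=\delta(Q)$ at all the others.
\item $Q$ is \emph{ungated}: $\delta=\delta(Q)$ at every vertex.
\end{itemize}

We read words as paths from $o$, so that each letter of a word lies on a line.

\begin{definition}
Let a letter with name $s$ lie on the line $Q$. The letter \emph{descends} if it ends at the gate of $Q$. It is \emph{ungated} if $Q$ is ungated. It is \emph{anchored} if $s$ is an inner descent of some element of $\delta(Q)W_{\lk(s)}$, and \emph{loose} otherwise.
\end{definition}

The descending letters are exactly those along which $\ell\circ\delta$ decreases. The name of a letter which does not descend is a descent of the value of $\delta$ at its terminal vertex.

Given a pair $\{s,t\}$, the \emph{position} of a vertex $\xi$ is $\pos_{st}(\delta(\xi))$, and the \emph{height} of a line $Q$ named $s$ or $t$ is $\pos_{st}(\delta(Q))$. By the definition and Lemma \ref{inner}(b),
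\[\tag{1}
\text{letters on lines of height }2,\dots,m_{st}-1\text{ are anchored;}
\]
\[\tag{2}
\text{letters on lines of height }m_{st}\text{ are loose.}
\]

\begin{lemma}\label{comm}
Exchange two adjacent letters whose names commute. Then each of them stays ungated or gated, stays anchored or loose, and keeps the distances of its two ends from the gate, if there is one. If one of the two is neutral for a pair and the other is named in that pair, then the line of the latter keeps its height.
\end{lemma}

\begin{proof}
Let the names be $s$ and $c$. The exchange takes place in an $\{s,c\}$-component, where $\delta$ is given by a product of two profiles. So the old and the new $s$-line carry the same profile, and their values $\delta(Q)$ are equal or differ by right multiplication by $c\in\lk(s)$. The same holds with $s$ and $c$ interchanged.
\end{proof}

\section{The potential and the proof of Theorem B}

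\subsection{Marked words}

\begin{definition}\label{marked}
A \emph{marked word} is a null word $z$ which either has the empty mark, or is given with a factorisation $z=u\sigma v$ such that
\begin{itemize}
\item no letter of $u$ descends, and
\item the \emph{mark} $\sigma$ is a positive power of one letter, and runs along a gated line to its gate.
\end{itemize}
\end{definition}

Fix an integer $C_0\ge1$ which satisfies Lemma \ref{match} for all pairs, and put
\[
\kappa=6C_0+3,\qquad \kappa'=2(\kappa C_0+3C_0+1).
\]
Number the letters of $z$ from the left by $1,\dots,|z|$, and call these numbers their \emph{places}. For a marked word of length at most $n$ define
\begin{align*}
\Phi(z)&=\text{the sum of the places of the loose letters of }z,\\
\Psi(z)&=(2C_0+1)|z|+\text{the number of ungated letters of }z,\\
\Theta(z)&=\Phi(z)-\kappa\,|\sigma|\,|v|+\kappa' n\,\Psi(z).
\end{align*}
The middle term is $0$ if the mark is empty. Clearly $|\Theta|\le C_1n^2$, with $C_1$ depending only on $\Gamma$. By Lemma \ref{comm}, a commutation does not change $\Psi$ and changes $\Phi$ by at most $1$.

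\subsection{Preparatory results}

In this subsection $z=u\sigma v$ is a marked word, $\sigma$ is non-empty with name $s$, and the last letter of $u$ has a name $t$ linked to $s$. Both $s$ and $t$ are descents of the value of $\delta$ at the initial vertex of $\sigma$. So $\{s,t\}$ is a pair, and the line of $\sigma$ has height $m=m_{st}$. Positions, heights and neutrality refer to this pair.

The first lemma deals with the exchanges described in the Introduction.

\begin{lemma}\label{sort}
There is an integer $k\ge0$ such that at most $2k$ commutations inside $u$ lower $\Phi$ by $k$ and give a marked word with $u\sigma=u_1Z$, where:
\begin{itemize}
\item[(i)] $Z$ begins at a vertex of position $1$;
\item[(ii)] $Z$ is a shuffle of a neutral word $Y$ with a word $U$ in $s^{\pm1},t^{\pm1}$ which ends with $\sigma$;
\item[(iii)] all letters of $U$ lie on lines of height at least $2$.
\end{itemize}
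\end{lemma}

\begin{proof}
Take the longest suffix of $u$ whose letters are neutral or named $s$ or $t$, and end at vertices of position at least $2$. It is non-empty. Let $\eta$ be its initial vertex. The position of $\eta$ is at least $1$, and if it is $1$ we are done with $k=0$.

Otherwise the suffix is preceded by a letter whose name $r\notin\{s,t\}$ is a descent of $\delta(\eta)$ and is linked to $s$ or $t$. By Lemma \ref{lock}, $\eta$ has position $2$. Write $\{s,t\}=\{p,q\}$ with $p\in\Des(\delta(\eta))$. The same lemma shows that $p$ is inner for $q$, that $r$ commutes with $p$, that $r,q\in\Des(\delta(\eta)p)$, and that $m_{rq}\ge4$.

Follow $u$ backwards from $\eta$. By Lemma \ref{inner}(a), each letter we meet is named $p$ or commutes with $p$, and $p$ remains a descent which is inner for $q$, until we meet a $p$-letter which starts at a gate. Such a letter exists, since $\delta(o)=1$. Let $E$ be the subword of $u$ from this letter to $\eta$. All $p$-letters of $E$ are anchored.

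Let $w$ be the value of $\delta$ at the end of a letter of $E$. Then $q\in\Des(wp)$, because $p$ is inner for $q$. We show by backward induction along $E$ that
\[
\pos_{rq}(wp)\ge m_{rq}-1\ge3 .
\]
This holds at $\eta$. Consider a letter of $E$, with name $c\ne p$, at whose end it holds. Then $c\in\Des(wp)$, and $c\ne q$ because $c$ commutes with $p$. By Lemma \ref{lock}, either $c$ commutes with $r$ and $q$, or $c=r$. In the first case $\pos_{rq}$ is the same at the start of the letter. In the second case $\pos_{rq}(wp)=m_{rq}$, and it drops by at most $1$. This completes the induction. In the second case $r$ is also an outer descent of $wp\in wW_{\lk(r)}$, so the letter is loose by Lemma \ref{inner}(b).

Thus $E$ consists of anchored $p$-letters, loose $r$-letters, and neutral letters which commute with $r$. Leave the neutral letters in their places. Fill the other places with the $r$-letters followed by the $p$-letters, each in their old order. The $r$-letters move to the left by a total distance $k$, and the $p$-letters move to the right by the same total. This takes at most $2k$ commutations. By Lemma \ref{comm} it lowers $\Phi$ by $k$ and creates no descending letter.

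Let $Z$ start at the first $p$-letter of the rearranged $E$. This letter starts at a gate. Between it and $\eta$ there are only neutral letters and $p$-letters which do not change $\delta$. So it goes from position $1$ to position $2$, and (i)--(iii) hold.
\end{proof}

Let $\xi$ be the initial vertex of $Z$. By Lemma \ref{comm}, the types and heights of the letters in any shuffle of $U$ with $Y$ can be read off from the path $UY$ starting at $\xi$. The same applies to any other word in $s^{\pm1},t^{\pm1}$ in place of $U$.

Identify the $\{s,t\}$-component of $\xi$ with the Cayley graph of $G$, so that its profile has one of the two forms in Definition \ref{profile}. Let $\xi'$ be the terminal vertex of the path $U$ from $\xi$. It is the gate of a line of height $m$. So $\xi$ and $\xi'$ are low, and the low word of $\xi$ has at most one syllable.

Let $V$ be the free reduction of (low word of $\xi$)$^{-1}\cdot$(low word of $\xi'$). It labels a path of low vertices from $\xi$ to $\xi'$, and $\|V\|\le m$. If $\|V\|=m$, then the profile is of vertex type and the first syllable of $V$ runs to the root, which is the gate of its line. In that case let $\sigma'$ be this syllable. Otherwise let $\sigma'$ be empty.

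Put $D=1+|U|-|V|$ and fix a matching as in Lemma \ref{match}.

\begin{lemma}\label{compare}
\begin{itemize}
\item[(a)] $|V|\le|U|$.
\item[(b)] A letter of $U$ matched to an ungated letter of $V$ is ungated. A letter of $U$ matched to a loose letter of $V$ is loose.
\item[(c)] $|\sigma|\le|\sigma'|+C_0D$.
\item[(d)] If $|V|=|U|$, then $\|V\|=m$ and $V$ has no ungated letters. If moreover $U$ has no ungated letters, then $|\sigma|\le|\sigma'|$, and $V$ has at most as many loose letters as $U$.
\end{itemize}
\end{lemma}

\begin{proof}
The path $U$ visits a vertex of position $m$, so $U\ne V$. Lemma \ref{syll}(c) gives (a), and shows that $\|V\|=m$ if $|V|=|U|$.

The letters of $V$ lie on lines of height less than $m$. Such a line is ungated only if it is the root of a profile of line type. This completes the proof of the first sentence of (d).

(b) Let a letter of $V$ be ungated, so that it lies on the root of a profile of line type. Every low vertex is joined to the root by at most $m-2$ syllables. By Lemma \ref{par}, the other lines parallel to the root have no low vertex, and so they are ungated.

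Let a letter of $V$ be loose. By (1) its line has height $1$. Every line of height less than $m$ is joined to this line by at most $m-2$ syllables. By Lemma \ref{par}, the matched letter lies on the same line or on a line of height $m$. It is loose in both cases, using (2).

(c) The line of $\sigma$ contains $\xi'$ and carries no letter of $V$. It is joined to the line of the $i$-th syllable of $V$ by $\|V\|-i$ syllables. By Lemma \ref{par}, letters of $\sigma$ can only be matched to letters of $\sigma'$.

(d) Now the profile is of vertex type. Write $\{s,t\}=\{p,q\}$, where $\xi=p^k$. The low word of $\xi'$ begins with $q$; let $l_1,\dots,l_{m-1}$ be its exponents.

Every vertex on a gated line is represented by a reduced word with at most $m$ syllables. Let $k_1,\dots,k_m$ be the exponents of such a word, with zeros added at the end if necessary. Put
\[
(f_1,f_2)=\begin{cases}(|k_1|,|k_m|)&\text{if the word begins with }p^{\pm1},\\ (|k_m|,|k_1|)&\text{otherwise,}\end{cases}
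\qquad f_3=\sum_{1<i<m}|k_i| .
\]
By Lemma \ref{syll}(b), these numbers depend only on the vertex. A letter on a gated line changes exactly one of them, by $\pm1$. It changes $f_1$ or $f_2$ exactly when its line has height $1$ or $m$.

From $\xi$ to $\xi'$ the triple $(f_1,f_2,f_3)$ changes from $(|k|,0,0)$ to $(0,|l_1|,\sum_{i>1}|l_i|)$. The absolute values of the three changes add up to $|V|=|U|$. So exactly $|k|$ letters of $U$ change $f_1$, and exactly $|l_1|$ letters change $f_2$.

Every letter of $\sigma$ changes $f_1$. Hence $|\sigma|\le|k|=|\sigma'|$. By Lemma \ref{sort}(iii), the $|k|+|l_1|$ letters just counted lie on lines of height $m$, so they are loose by (2). By (1), $V$ has at most $|k|+|l_1|$ loose letters.
\end{proof}

\subsection{Proof of Theorem B}

Let $z$ be a non-empty marked word. We first enlarge the mark. This costs no area and does not increase $\Theta$.

If the mark is empty, we mark the first descending letter. There is one, because $z$ is a closed path at $o$ and its first letter increases $\ell\circ\delta$. Then, as long as the last letter of $u$ equals the letter of which $\sigma$ is a power, we add it to $\sigma$.

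Let $s$ be the name of $\sigma$. The word $u$ is non-empty, since $s$ is a descent of the value of $\delta$ at its terminal vertex. Let $t$ be the name of the last letter of $u$.

\medskip
\noindent{\bf Case 1: $t=s$.} The last letter of $u$ is inverse to the first letter of $\sigma$. Cancel them. This costs no area and does not increase $\Phi$. The middle term of $\Theta$ increases by at most $\kappa n$, and $\Psi$ drops by at least $2$. So $\Theta$ decreases.

\medskip
\noindent{\bf Case 2: $t$ commutes with $s$.} Move the last letter of $u$ to the right of $\sigma$. By Lemma \ref{comm} we obtain a marked word. The area is at most $|\sigma|$, and $\Phi$ increases by at most $|\sigma|$. The middle term drops by $\kappa|\sigma|$. So $\Theta$ drops by at least $|\sigma|$.

\medskip
\noindent{\bf Case 3: $t$ is linked to $s$.} First apply Lemma \ref{sort}. This lowers $\Theta$ by $k\ge0$ and has area at most $2k$. It remains to find a further step which lowers $\Theta$ by more than its area.

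Replace $Z$ by the shuffle $Z'$ of $V$ with $Y$ given by Lemma \ref{match}(b). This has area at most $C_0D|Z|$, and by Lemma \ref{compare}(a) it does not increase the length. In this replacement the matched letters and the letters of $Y$ move at most $C_0D$ places to the right, and the letters of $v$ do not move to the right. The letters of $u_1$, $Y$ and $v$ keep their types. By Lemma \ref{compare}(b), $\Phi$ therefore increases by at most
\[\tag{3}
C_0D|Z|+C_0Dn\le2C_0Dn .
\]

Next move the letters of $\sigma'$ to the front of $Z'$, and take $\sigma'$ as the new mark. The result $z'$ is a marked word. Put $N=|Z'|-|\sigma'|$. This move uses at most $|\sigma'|N$ commutations, so it increases $\Phi$ by at most $|\sigma'|N$.

The middle term of $\Theta$ has dropped by
\[\tag{4}
\kappa|\sigma'|N+\kappa\,(|\sigma'|-|\sigma|)\,|v| .
\]
Let $a$ denote the area of the two moves plus the increase of $\Phi$. We must show that the last two terms of $\Theta$ together drop by more than $a$.

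\smallskip
\emph{Subcase 1: $|V|<|U|$, or $U$ has an ungated letter.} We claim that $\Psi$ drops by at least $D/2$.

If $\varepsilon=|U|-|V|\ge1$, then $D\le2\varepsilon$. By Lemma \ref{compare}(b), the number of ungated letters grows by at most $C_0D\le2C_0\varepsilon$. So $\Psi$ drops by at least $\varepsilon\ge D/2$. If $\varepsilon=0$, then $D=1$, and the number of ungated letters drops by Lemma \ref{compare}(d). This proves the claim.

By (3) we have $a\le3C_0Dn+2|\sigma'|N$. By (4) and Lemma \ref{compare}(c), the last two terms of $\Theta$ drop by at least
\[
\kappa|\sigma'|N-\kappa C_0Dn+\tfrac12\kappa'Dn=\kappa|\sigma'|N+(3C_0+1)Dn>a .
\]

\emph{Subcase 2: $|V|=|U|$ and $U$ has no ungated letters.} Now $D=1$, and Lemma \ref{compare}(d) shows that $\Psi$ is unchanged and that $1\le|\sigma|\le|\sigma'|$. It also shows that $Z'$ has at most as many loose letters as $Z$. Hence, to bound the increase of $\Phi$ in the first move, we may count places from the beginning of $Z$. This improves (3) to $2C_0|Z|$.

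Since $\|V\|=m$, we have $N\ge1$, and so $|Z|=|\sigma'|+N\le2|\sigma'|N$. Therefore
\[
a\le3C_0|Z|+2|\sigma'|N\le(6C_0+2)|\sigma'|N<\kappa|\sigma'|N ,
\]
whereas (4) is at least $\kappa|\sigma'|N$.

\smallskip
In every case we have found a marked word $z'$ with the required properties. This proves Theorem B, and with it the Main Theorem. \hfill$\Box$

\medskip
\noindent{\bf Remark.} The proof of Theorem A uses only that the blocks of spherical sets have at most two elements, so it applies to all locally reducible Artin groups. The triangles $2,3,m$ with $m\ge6$ are excluded for the sake of Lemmas \ref{lock} and \ref{double}. For such graphs, and for graphs with irreducible spherical subsets of rank at least three, we obtain no new bound.

\end{document}
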